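\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\mdim}{{\rm mdim}}
\newcommand{\rc}{{\rm rc}}
\newcommand{\MU}{{\rm MU}}
\DeclareMathOperator{\rank}{rank}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\Cb}{{\mathbb C}}
\newcommand{\Fb}{{\mathbb F}}
\newcommand{\Ib}{{\mathbb I}}
\newcommand{\Nb}{{\mathbb N}}
\newcommand{\Rb}{{\mathbb R}}
\newcommand{\Sph}{{\mathbb S}}
\newcommand{\Zb}{{\mathbb Z}}

\begin{document}

\title[Mean Dimension and Comparison]{Mean Dimension and Radius of Comparison without Rokhlin Towers}
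\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every minimal action of a countably infinite amenable group on a compact metrizable space, the radius of comparison of the crossed product is at least half the mean dimension. This is the lower bound in the Phillips-Toms conjecture, previously known for free minimal actions with the uniform Rokhlin property. In particular, a simple crossed product of this kind can be $\cZ$-stable only when the mean dimension is zero.
\end{abstract}

\maketitle

\section{Introduction} \label{S-introduction}

The mean dimension $\mdim(X)$ of Gromov \cite{Gromov} and Lindenstrauss-Weiss \cite{LW} counts the parameters per group element in an action of a countable amenable group $G$ on a compact metrizable space $X$. The radius of comparison $\rc(A)$ of Toms \cite{Toms} measures how far the traces of a unital $C^*$-algebra $A$ are from determining the order on its positive elements. Giol and Kerr \cite{GK} connected the two by carrying Villadsen's Chern class obstruction \cite{Villadsen} over to certain minimal subshifts. Phillips and Toms conjectured that $\rc(C(X)\rtimes G)=\frac12\mdim(X)$ for all free minimal actions of countably infinite amenable groups (see \cite{HP} and \cite[Conjecture 6.3.2]{Gardella}).

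Niu \cite{Niu} proved the inequality $\le$ for actions with two further properties, the uniform Rokhlin property (URP) and Cuntz comparison of open sets. In the other direction, Hirshberg and Phillips \cite{HP} gave lower bounds for all amenable groups, in terms of cohomological substitutes for mean dimension. The conjecture was recently proved for $G=\Zb$ by OpenAI \cite{OAI1, OAI2}, using complex cobordism. Elliott and Niu \cite[Theorem 1.2]{EN} extended that argument and obtained the inequality $\ge$ for free minimal actions with the URP. The URP asks for disjoint open towers in $X$ which have F{\o}lner shapes and nearly fill $X$ for every invariant measure. It is not known whether all free minimal actions have it; see the introduction of \cite{Naryshkin}.

Our purpose is to prove
$$\rc(C(X)\rtimes G)\ge \tfrac12\mdim(X)$$
for every minimal action of every countably infinite amenable group. Neither towers nor freeness are assumed. We do not prove the opposite inequality, which remains open in general.

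Like Li's sofic mean dimension \cite{Li}, which is measured on spaces of approximately equivariant maps from a finite model of $G$ to $X$, our argument needs no towers. Our models are F{\o}lner sets. All tiling takes place in the model, where it is always possible, and disjoint unions of models correspond to Cartesian powers of $X$. The difficulty is that a positive element of the crossed product cannot see a tiling of the model. In \cite{OAI1, EN} a test bundle is attached to each tile, and towers serve to locate the tiles inside $X$. We attach test bundles to all possible positions at once. This is affordable because of the main new ingredient, a family of bundles whose rank is a negligible fraction of the dimension of the base, and whose dual Chern classes nevertheless survive almost to the top degree modulo a prescribed prime. An error-correcting subspace makes these tests insensitive to sparse changes of the coordinates. The use of complex cobordism, of sparse translations, and of a contradiction with a nearly optimal cover is taken from \cite{OAI1, OAI2, EN}.

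Section~\ref{S-powers} describes mean dimension through powers of covers and maps to cubes. In Section~\ref{S-compression} we show that the vanishing of a cobordism class lowers the order of a high power of a cover. The bundles are constructed in Section~\ref{S-flags}, and the inequality is proved in Section~\ref{S-radius}.

We close the introduction with our conventions. The group $G$ is countably infinite and amenable, with identity $e_G$, and acts continuously on a nonempty compact metrizable space $X$. The set of invariant Borel probability measures is $M(X,G)$. A statement holds for {\it sufficiently invariant} $F$ if there are a finite $K\subseteq G$ and $\delta>0$ such that it holds for all nonempty finite $F\subseteq G$ with $|KF\setminus F|<\delta|F|$. We put $[n]=\{1,\dots,n\}$. The space $\Rb^n$ carries the maximum norm, and $\Cb^n$ the Hilbert norm. A vector is {\it $s$-sparse} if at most $s$ of its coordinates are nonzero, and $Z^n_s$ is the set of $s$-sparse vectors in $[-2,2]^n$.

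\section{Mean Dimension and Powers of Covers} \label{S-powers}

This section reduces upper bounds for mean dimension to a perturbation problem for maps into cubes.

The order of a finite open cover $\cU$ is the largest number of its members with a common point, minus one, and $\cD(\cU)$ is the least order of a finite open refinement. The quantity $\cD$ does not increase under pullback and is subadditive under joins \cite[Corollary 2.5]{LW}. For finite $F\subseteq G$ put $\cU^F=\bigvee_{g\in F}g^{-1}\cU$. As $F$ becomes more invariant, $\cD(\cU^F)/|F|$ tends to a finite limit $\mdim(\cU)$, and $\mdim(X)=\sup_\cU\mdim(\cU)$.

For a finite open cover $\cV$ of $X$, let $\cV^{\times u}$ be the product cover of $X^u$. By subadditivity the limit
$$\cD_\infty(\cV)=\lim_{u\to\infty}\cD(\cV^{\times u})/u$$
exists and equals the infimum. If $G$ is modelled on $u$ disjoint copies of a F{\o}lner set $F$, then Li's space of approximately equivariant maps contains a copy of $X^u$, on which his cover restricts to $(\cU^F)^{\times u}$. Lemma~\ref{L-powers} below is thus a counterpart of his result that such models compute $\mdim(X)$ \cite[Section 3]{Li}. It rests on the quasitiling theorem.

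\begin{lemma}[\cite{OW}] \label{L-OW}
Let $\theta>0$. There are finite sets $F_1,\dots,F_l\subseteq G$ containing $e_G$, as invariant as we wish, such that every sufficiently invariant $F$ has subsets $C_1,\dots,C_l$ with $F_kC_k\subseteq F$ for all $k$ and
$$\sum_k|F_k||C_k|\le(1+\theta)|F|,\qquad \Big|F\setminus\bigcup_kF_kC_k\Big|\le\theta|F|.$$
\end{lemma}

\begin{lemma} \label{L-powers}
If $\cD_\infty(\cU^F)\le m'|F|$ for all sufficiently invariant $F$, then $\mdim(\cU)\le m'$.
\end{lemma}
\begin{proof}
Let $\theta>0$, and take sets $F_k$ in Lemma~\ref{L-OW} which satisfy the hypothesis. There is a constant $C$ with $\cD((\cU^{F_k})^{\times u})\le u(m'+\theta)|F_k|+C$ for all $k$ and $u$. Pulling back along the maps $x\mapsto(cx)_{c\in C_k}$, we obtain
$$\cD(\cU^F)\le(m'+\theta)(1+\theta)|F|+lC+\theta|F|\cD(\cU)$$
for sufficiently invariant $F$. Since $G$ is infinite, $lC/|F|\to0$. Now let $\theta\to0$.
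\end{proof}

\begin{definition} \label{D-adapted}
Let $\cV$ be a finite open cover of a compact metrizable space $Y$. A continuous map $f:Y\to[-1,1]^n$ is {\it adapted} to $\cV$ if, for every $\epsilon\in\{\pm1\}^n$, the set $\{y:\epsilon_if_i(y)>-1\text{ for all }i\}$ is a finite disjoint union of open sets, each lying in a member of $\cV$.
\end{definition}

This property is preserved by pullback. If $f$ and $f'$ are adapted to $\cV$ and $\cV'$, then $(f,f')$ is adapted to $\cV\vee\cV'$. In particular the product map $f^{\times u}$ is adapted to $\cV^{\times u}$.

\begin{lemma} \label{L-adapted}
Let $\cV$ be a finite open cover of a compact metrizable space $Y$.
\begin{enumerate}
\item Some map $Y\to[-1,1]^{\cD(\cV)}$ is adapted to $\cV$.
\item Let $f:Y\to[-1,1]^n$ be adapted to $\cV$. Suppose that $f':Y\to\Rb^n$ is continuous, $\|f'-f\|\le1/2$, and every value of $f'$ has at least $j$ nonzero coordinates. Then $\cD(\cV)\le n-j$. In particular, $\cD(\cV)\le n$.
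\end{enumerate}
\end{lemma}
\begin{proof}
(1). Put $n=\cD(\cV)$. A partition of unity gives a map $\varphi$ from $Y$ to a finite simplicial complex $K$ of dimension at most $n$, under which the preimage of each open vertex star lies in a member of $\cV$. Sending the vertices to points in general position gives a map $\psi:K\to\Rb^n$ which is affine and injective on each simplex. Its fibers are finite. By compactness there is $\delta>0$ such that the $\psi$-preimage of any open cube of side $\delta$ is a finite disjoint union of open sets, each contained in a vertex star. Take $f_i=\cos(2\pi(\psi_i\circ\varphi)/\delta)$. Each set in Definition~\ref{D-adapted} is then the preimage under $\psi\circ\varphi$ of finitely many disjoint open cubes of side $\delta$.

(2). We may take $j$ to be an integer. By compactness there is $0<\tau\le1/2$ such that every value of $f'$ has at least $j$ coordinates of modulus at least $\tau$. Truncating the coordinates of $f'/\tau$ at $\pm1$ gives a map $f''$ into the $(n-j)$-skeleton of $[-1,1]^n$, with $f''_i=f_i$ wherever $f_i=\pm1$. The cover of this skeleton by the sets $\{x:\epsilon_ix_i>-1\text{ for all }i\}$ has a finite open refinement of order at most $n-j$. The $f''$-preimage of each member of the refinement lies in one of the sets of Definition~\ref{D-adapted}. Splitting the preimages accordingly yields a refinement of $\cV$ and does not raise the order.
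\end{proof}

Given $f:X\to[-1,1]^D$ and a finite set $I\subseteq G\times[D]$, write $f_I(x)=(f_j(gx))_{(g,j)\in I}$.

\begin{lemma} \label{L-local}
Let $\cU$ be a finite open cover of $X$ and $\eta>0$. There are $D\in\Nb$ and a continuous $f:X\to[-1,1]^D$ such that every sufficiently invariant $F$ admits $I\subseteq F\times[D]$ with $|I|\le(\mdim(\cU)+\eta)|F|$ and $f_I$ adapted to $\cU^F$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{L-OW} with sets satisfying $\cD(\cU^{F_k})\le(\mdim(\cU)+\theta)|F_k|$. Put $F_0=\{e_G\}$. Let $f$ consist of $l+1$ blocks, the $k$th being a map adapted to $\cU^{F_k}$ as in Lemma~\ref{L-adapted}(1). (Add a zero coordinate if all blocks are empty.) Given $F$, put $C_0=F\setminus\bigcup_{k\ge1}F_kC_k$, and let $I$ consist of the pairs $(c,j)$ with $c\in C_k$ and $j$ in the $k$th block, $0\le k\le l$. Then $f_I$ is adapted to $\cU^F$, and
$$|I|\le(\mdim(\cU)+\theta)(1+\theta)|F|+\theta|F|\cD(\cU).$$
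A small enough $\theta$ gives the required bound.
\end{proof}

\section{Compression} \label{S-compression}

Here we give a criterion for the existence of the perturbation in Lemma~\ref{L-adapted}(2), after passage to a power. We write $\MU$ for complex cobordism.

\begin{definition} \label{D-obstruction}
Let $Y$ be a compact polyhedron and $f:Y\to[-1,1]^n$ a piecewise linear map. Put $\Phi(y,z)=f(y)-z$. For an integer $s\ge0$, let
$$o_s(f)\in\MU^n\big(Y\times Z^n_s,\{\|\Phi\|\ge1/4\}\big)$$
be the pullback under $\Phi$ of a generator of $\MU^n(\Rb^n,\{\|x\|\ge1/4\})\cong\Zb$.
\end{definition}

\begin{theorem} \label{T-compression}
Suppose that $s<n$ and $o_s(f)=0$. Then there are $M\in\Nb$ and a continuous map $f':Y^M\to\Rb^{nM}$ with $\|f'-f^{\times M}\|\le1/2$, every value of which has at least $sM/4$ nonzero coordinates.
\end{theorem}

Theorem~\ref{T-compression} is a variant of the compression theorem \cite[Theorem 1.3]{OAI2}, restated in \cite[Section 3]{EN}. The hypothesis of that theorem concerns one particular bundle over a torus, whose rank is too large for us, so we give a proof.

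Let $\Sph$ be the sphere spectrum and $\Ib$ the fiber of the unit $\Sph\to\MU$. The Adams-Novikov tower is $\cdots\to\Ib^{\wedge2}\to\Ib\to\Sph$. The deep input is the following consequence of the nilpotence theorem \cite{DHS}, due to Hopkins and Smith. It says that this tower has a vanishing curve of sublinear growth; see \cite{Mathew}, and also \cite{HPS}.

\begin{theorem} \label{T-HS}
For every $C>0$ there is $j_0$ with the following property. If $j\ge j_0$ and $T$ is a finite spectrum with cells of dimension at most $Cj$, then every map $T\to\Sph$ which factors through $\Ib^{\wedge j}\to\Sph$ is null.
\end{theorem}

The next lemma is a case of the filtered product theorem of \cite{OAI2}. We derive it from Theorem~\ref{T-HS}.

\begin{lemma} \label{L-filtered}
Let $(K,K')$ be a finite pointed CW pair and $\gamma:K\to S^n$ a pointed map whose restriction to $K'$ represents $0$ in $\widetilde{\MU}{}^n(K')$. Let $K_u\subseteq K^{\wedge u}$ be the union of the smash products in which at least $u/2$ factors are $K'$ and the others are $K$. Then $\gamma^{\wedge u}|_{K_u}$ is stably null for large $u$.
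\end{lemma}
\begin{proof}
Pass to suspension spectra. By hypothesis $\Sigma^{-n}\gamma|_{K'}$ lifts to $\Ib$. A lift and a homotopy define a map from the tower $\cdots\to*\to\Sigma^{-n}K'\to\Sigma^{-n}K$ to the Adams-Novikov tower. The latter is multiplicative: the equivalence $\Sph\wedge\Sph\simeq\Sph$ is covered by a map of towers
$$\operatorname*{hocolim}_{i+i'\ge j}\ \Ib^{\wedge i}\wedge\Ib^{\wedge i'}\longrightarrow\Ib^{\wedge j},$$
the one which induces products in the spectral sequence \cite[Section 2.3]{Ravenel}. Multiply $u$ copies of our map, and look at level $j=\lceil u/2\rceil$. This factors $\Sigma^{-nu}K_u\to\Sph$ through $\Ib^{\wedge j}$. Since $\dim K_u\le2j\dim K$, Theorem~\ref{T-HS} applies.
\end{proof}

The perturbation supplied by Lemma~\ref{L-filtered} depends on $z$ and on suspension coordinates. We first absorb both into an auxiliary variable which hardly has to move.

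\begin{lemma} \label{L-auxiliary}
Suppose that $o_s(f)=0$. There are $u,d\in\Nb$ such that for every $\kappa>0$ there is a continuous map $(\varphi,\psi):Y^u\times\Rb^d\to\Rb^{nu}\times\Rb^d$ with the following properties:
\begin{enumerate}
\item $\|\varphi(y,w)-f^{\times u}(y)\|\le1/2$ and $\|\psi(y,w)-w\|\le\kappa$;
\item if $\psi(y,w)=0$, then $\varphi(y,w)$ is not $(su/2)$-sparse.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $K$ be the quotient of $Y\times[-2,2]^n$ by $\{\|\Phi\|\ge1/4\}$, let $K'$ be the image of $Y\times Z^n_s$ together with the base point, and let $\gamma:K\to S^n$ be induced by $\Phi$. Take $u$ from Lemma~\ref{L-filtered}. Let $Z\subseteq([-2,2]^n)^u$ be the set of vectors with at least $u/2$ blocks in $Z^n_s$. It contains $Z^{nu}_{su/2}$.

For $\lambda\in\Nb$ consider
$$\Psi:Y^u\times Z\times\Rb^\lambda\to\Rb^{nu}\times\Rb^\lambda,\qquad \Psi(y,z,w_2)=(f^{\times u}(y)-z,w_2).$$
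Put $B=[-1/4,1/4]^{nu+\lambda}$, $P=\Psi^{-1}(B)$ and $P_0=\Psi^{-1}(\partial B)$. Then $(P,P_0)$ is a compact polyhedral pair, and the induced map $P/P_0\to B/\partial B$ is the $\lambda$-fold suspension of $\gamma^{\wedge u}|_{K_u}$. Up to sign, its stable class is the coboundary of the class of $\Psi|_{P_0}:P_0\to\partial B$. So this coboundary is zero. The difference $\dim P-\dim\partial B$ is bounded above independently of $\lambda$, so for large $\lambda$ maps from $P$ and $P_0$ to $\partial B$ are in the stable range. By the exact cohomotopy sequence and the homotopy extension property, $\Psi|_{P_0}$ extends to a map $P\to\partial B$. Use this map on $P$ and $\Psi$ elsewhere. The result is a nowhere vanishing map $\Psi-(\delta_1,\delta_2)$ with $\|\delta_1\|,\|\delta_2\|\le1/2$. Extend $\delta_1$ and $\delta_2$ continuously to $Y^u\times\Rb^{nu}\times\Rb^\lambda$ with the same bounds.

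Put $d=nu+\lambda$. For $w=(w_1,w_2)\in\Rb^{nu}\times\Rb^\lambda$ define
\begin{align*}
\varphi(y,w)&=f^{\times u}(y)-\delta_1(y,w_1,w_2),\\
\psi(y,w)&=\big(w_1-\varphi(y,w),\ w_2-\delta_2(y,w_1,w_2)\big).
\end{align*}
Then $\|\varphi\|\le3/2$. Suppose that $\psi(y,w)=0$ and that $\varphi(y,w)$ is $(su/2)$-sparse. Then $w_1=\varphi(y,w)$ lies in $Z$, and $\Psi-(\delta_1,\delta_2)$ vanishes at $(y,w_1,w_2)$, which is impossible. This settles the case $\kappa=3/2$. For other $\kappa$ use $(\varphi(y,w/c),c\psi(y,w/c))$ with $c=2\kappa/3$.
\end{proof}

It remains to find the auxiliary variable inside further copies of $Y$.

\begin{proof}[Proof of Theorem~\ref{T-compression}]
Take $u$ and $d$ from Lemma~\ref{L-auxiliary}, and $b\in\Nb$ with $(n-s)ub\ge d$. Let $S$ be the set of $(sub/2)$-sparse vectors in $\Rb^{nub}$. A generic $d$-dimensional subspace $V\subseteq\Rb^{nub}$ contains no nonzero $(sub)$-sparse vector. Hence the formula $p(z+v)=v$, for $z\in S$ and $v\in V$, defines a map on $S+V$. This set is a finite union of subspaces, on each of which $p$ is linear. So $p$ extends to a continuous map $\Rb^{nub}\to V$. Identify $V$ linearly with $\Rb^d$.

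Put $M=2ub$, and write points of $Y^M$ as $y=(y_1,\dots,y_b,y')$ with $y_i\in Y^u$ and $y'\in Y^{ub}$. Let $H_0(y)=f^{\times ub}(y')$. For $i=1,\dots,b$ in turn, take $(\varphi_i,\psi_i)$ from Lemma~\ref{L-auxiliary} with a constant $\kappa_i$, and set
$$w_i=p\circ H_{i-1},\qquad f'_i(y)=\varphi_i(y_i,w_i(y)),$$
$$H_i(y)=H_{i-1}(y)+\psi_i(y_i,w_i(y))-w_i(y).$$
If $H_i(y)\in S$, then $p(H_{i-1}(y))=w_i(y)-\psi_i(y_i,w_i(y))$, and so $\psi_i(y_i,w_i(y))=0$. Therefore the compact image of $(f'_i,H_i)$ misses the closed set
$$\{z\in\Rb^{nu}:z\text{ is }(su/2)\text{-sparse}\}\times S.$$
Choosing the $\kappa_i$ successively small enough, we can make the same true of $(f'_i,H_b)$ for every $i$, and also have $\|H_b-H_0\|\le1/2$.

Let $f'=(f'_1,\dots,f'_b,H_b)$. At each point, either $H_b$ has more than $sub/2$ nonzero coordinates, or every $f'_i$ has more than $su/2$. In both cases $f'$ has more than $sM/4$.
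\end{proof}

We shall verify the hypothesis of Theorem~\ref{T-compression} with characteristic classes. For a complex vector bundle $E$, let $\bar c_i(E)\in\MU^{2i}$ be the components of the inverse of its total Conner-Floyd Chern class \cite{CF}. They map to the usual dual Chern classes in integral cohomology. If $E$ embeds in a trivial bundle of rank $Q$, they are the Chern classes of a complement, so $\bar c_i(E)=0$ for $i>Q$. For a closed connected oriented manifold $L$, the groups $\MU^j(L)$ vanish for $j>\dim L$, and we identify $\MU^{\dim L}(L)$ with $H^{\dim L}(L;\Zb)=\Zb$.

\begin{lemma} \label{L-kill}
In the setting of Definition~\ref{D-obstruction}, let $\cL\subseteq(-1/4,1/4)^n$ be a closed connected oriented smooth submanifold with trivial normal bundle. Let $\cE$ be a complex vector bundle on $\cL$ whose pullback to $\Lambda=\Phi^{-1}(\cL)\subseteq Y\times Z^n_s$ embeds in a trivial bundle of rank $Q$. If $i>Q$ and $\zeta\in\MU^{\dim\cL-2i}(\cL)$, then the integer $\bar c_i(\cE)\zeta$ annihilates $o_s(f)$.
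\end{lemma}
\begin{proof}
Let $N$ be an open tubular neighborhood of $\cL$, and $\vartheta\in\MU^*(N,N\setminus\cL)$ the Thom class of a normal framing. Pull $\cE$ and $\zeta$ back to $N$. By excision,
$$\omega=\bar c_i(\cE)\,\zeta\,\vartheta\in\MU^n(\Rb^n,\Rb^n\setminus\cL).$$
Its image in $\MU^n(\Rb^n,\{\|x\|\ge1/4\})=\Zb$ is $\pm\bar c_i(\cE)\zeta$, as one sees in integral cohomology. So it is enough to show $\Phi^*\omega=0$. The embedding of $\Phi^*\cE$ extends from the closed set $\Lambda$ to an open neighborhood $O\subseteq\Phi^{-1}(N)$. Thus $\Phi^*\bar c_i(\cE)$ vanishes on $O$, and $\Phi^*\omega$ vanishes in $\MU^n(O,O\setminus\Lambda)$. By excision this group is $\MU^n(Y\times Z^n_s,(Y\times Z^n_s)\setminus\Lambda)$.
\end{proof}

\section{Bundles of Small Rank} \label{S-flags}

We now construct the bundles to which Lemma~\ref{L-kill} will be applied.

\begin{definition} \label{D-test}
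Let $0<\alpha<1/4$ and $\varepsilon>0$. An {\it $(\alpha,\varepsilon)$-test} is a tuple $(t,L,E,q,\zeta)$ in which $t\in\Nb$ and
\begin{enumerate}
\item $L\subseteq\Rb^t$ is a closed connected oriented smooth submanifold with trivial normal bundle, and no difference of two distinct points of $L$ is $(2\alpha t)$-sparse;
\item $E$ is a complex subbundle of $L\times\Cb^t$ of rank at most $\varepsilon t$;
\item $q\ge(\frac12-2\alpha)t$ is an integer, and $\zeta\in\MU^{\dim L-2q}(L)$.
\end{enumerate}
The {\it degree} of the test is the integer $\bar c_q(E)\zeta$.
\end{definition}

\begin{theorem} \label{T-tests}
For all $0<\alpha<1/4$ and $\varepsilon>0$ there are finitely many $(\alpha,\varepsilon)$-tests whose degrees have greatest common divisor $1$.
\end{theorem}

A test of nonzero degree could be obtained from an ample line bundle, but it would only show that $o_s(f)$ is a torsion class. The work lies in avoiding a given small prime.

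Let $L_k$ be the manifold of complete flags in $\Cb^k$, of real dimension $k(k-1)$. For a prime $\ell$, the ring $H^*(L_k;\Fb_\ell)$ is the quotient of $\Fb_\ell[x_1,\dots,x_k]$ by the ideal generated by the elementary symmetric polynomials, where the $x_i$ are first Chern classes of line bundles. We order monomials lexicographically with $x_1>\dots>x_k$. The ideal contains the complete symmetric polynomial of degree $i$ in $x_i,\dots,x_k$, whose leading monomial is $x_i^i$. As the quotient has dimension $k!$, the initial ideal is $(x_1,x_2^2,\dots,x_k^k)$. Thus a polynomial is nonzero in $H^*(L_k;\Fb_\ell)$ whenever its leading monomial divides $\prod_ix_i^{i-1}$.

\begin{lemma} \label{L-Dickson}
Fix a prime $\ell$ and $w\in\Nb$, and put $B=\ell^w-1$. For every large $k$ there is a direct sum $E$ of line bundles on $L_k$ such that $q:=B\rank E$ equals $k^2/2-O(k)$, and the image of $\bar c_q(E)$ in $H^{2q}(L_k;\Fb_\ell)$ is nonzero.
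\end{lemma}
\begin{proof}
For $1\le i\le k-w+1$, let $V_i$ be the $\Fb_\ell$-span of $x_i,\dots,x_{i+w-1}$ in the polynomial ring. Let $\Delta_i$ be the product of the $B$ nonzero elements of $V_i$, the top Dickson invariant up to sign. The polynomial $\prod_{\lambda\in V_i}(T+\lambda)$ is additive in $T$, so its derivative is the constant $\Delta_i$. Taking the logarithmic derivative at $T=1$ gives the classical identity of formal power series
\begin{equation} \label{E-Dickson}
\sum_{\lambda\in V_i}\frac1{1+\lambda}=\frac{\Delta_i}{\prod_{\lambda\in V_i}(1+\lambda)}=\Delta_i+\text{terms of higher degree}.
\end{equation}

Put $m_i=\lfloor(i-1)/B\rfloor$ and $q=B\sum_im_i$. Then $q=k^2/2-O(k)$. The leading monomial of $\Delta_i$ has the form $\prod_{j=0}^{w-1}x_{i+j}^{\beta_j}$, where the $\beta_j$ do not depend on $i$ and have sum $B$. Hence the exponent of $x_r$ in the leading monomial of $\prod_i\Delta_i^{m_i}$ is
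$$\sum_j\beta_jm_{r-j}\le\sum_j\beta_j\frac{r-1}{B}=r-1,$$
where undefined $m_i$ are read as $0$. So $\prod_i\Delta_i^{m_i}$ is nonzero in $H^{2q}(L_k;\Fb_\ell)$.

Now sum $\prod_i\prod_{j=1}^{m_i}(1+\lambda_{i,j})^{-1}$ over all choices of $\lambda_{i,j}\in V_i$. By \eqref{E-Dickson}, the component of the sum in polynomial degree $q$ is $\prod_i\Delta_i^{m_i}$. Therefore at least one summand has nonzero component in $H^{2q}(L_k;\Fb_\ell)$. For that choice, let $E$ be a direct sum of line bundles whose first Chern classes reduce to the $\lambda_{i,j}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-tests}]
It is enough to find, for each prime $\ell$, a test of degree prime to $\ell$. For then we take one for $\ell=2$, and one for each prime dividing its degree.

Choose $w$ with $B=\ell^w-1\ge1/\varepsilon$. For large $k$, take $E$ and $q$ from Lemma~\ref{L-Dickson}, and put $t=\lceil k^2/(1-2\alpha)\rceil$. Then $q/t\to\frac12-\alpha$ as $k\to\infty$, so $q\ge(\frac12-2\alpha)t$ for large $k$. Also $2q\le\dim L_k\le t$, so $\rank E\le\varepsilon t$. A complex bundle on $L_k$ embeds in a trivial bundle with a complement of rank $\frac12\dim L_k$, so $E$ embeds in $L_k\times\Cb^t$. By Poincar\'e duality there is a monomial $\zeta$ in the Conner-Floyd classes lifting $x_1,\dots,x_k$ such that the integer $\bar c_q(E)\zeta$ is prime to $\ell$.

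Realize $L_k$ as the set of Hermitian matrices with eigenvalues $1,\dots,k$. Its normal bundle in the $k^2$-dimensional space of Hermitian matrices is trivialized by the eigenvalues. Since $k^2\le t-2\alpha t$, a generic $k^2$-dimensional subspace of $\Rb^t$ contains no nonzero $(2\alpha t)$-sparse vector. Identify the Hermitian matrices with such a subspace, and let $L$ be the image of $L_k$.
\end{proof}

\section{Radius of Comparison} \label{S-radius}

Put $A=C(X)\rtimes G$. For positive matrices $b_0,b_1$ over $A$, write $b_0\precsim b_1$ if $b_0$ is a norm limit of matrices $v^*b_1v$. For a tracial state $\tau$, put $d_\tau(b)=\lim_k(\tau\otimes{\rm Tr})(b^{1/k})$. A number $r\ge0$ is a {\it comparison bound} if $b_0\precsim b_1$ whenever $d_\tau(b_0)+r<d_\tau(b_1)$ for all $\tau$. The {\it radius of comparison} $\rc(A)\in[0,\infty]$ is the infimum of the comparison bounds. (As $A$ is nuclear, its quasitraces are traces.) The restriction of $\tau$ to $C(X)$ is some $\mu\in M(X,G)$, and $d_\tau(b)=\int\rank b\,d\mu$ when the entries of $b$ lie in $C(X)$.

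\begin{theorem} \label{T-main}
For every minimal action of a countably infinite amenable group $G$ on a compact metrizable space $X$,
$$\rc(C(X)\rtimes G)\ge\tfrac12\mdim(X).$$
Without minimality one has $\rc(C(X)\rtimes G)\ge\frac12\mdim(X)-1$.
\end{theorem}

The case $G=\Zb$ of the first assertion is in \cite{OAI1}, and the case of free actions with the URP is in \cite{EN}. We prepare two lemmas, which produce the larger and the smaller element of a comparison.

Call a pair $0\le r<r'$ {\it admissible} if there are a positive diagonal matrix $b_1$ over $C(X)$ and a bounded upper semicontinuous function $\psi\ge\rank b_1$ on $X$ such that
\begin{equation} \label{E-admissible}
r<\inf_{\mu\in M(X,G)}\int\rank b_1\,d\mu,\qquad\sup_{\mu\in M(X,G)}\int\psi\,d\mu\le r'.
\end{equation}

\begin{lemma} \label{L-target}
The pair $(r,r+1)$ is always admissible. If the action is minimal and $X$ is infinite, then every pair $0\le r<r'$ is admissible.
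\end{lemma}
\begin{proof}
For the first assertion take the identity matrix of size $\lfloor r\rfloor+1$.

For the second, choose $r<c<r'$ and an integer $N>1/(r'-c)$. Orbits are infinite, so there is a nonempty open set $U$ whose closure has $N$ disjoint translates. Then $\mu(\overline U)\le1/N$ for all $\mu\in M(X,G)$. By minimality there is a finite partition of unity $(\phi_g)$ with $\phi_g$ supported in $g^{-1}U$. The function $h=c\sum_g\phi_g\circ g^{-1}$ vanishes off $U$ and has integral $c$ for every invariant measure. Let $b_1$ have diagonal entries $\max(h-i,0)$ for the integers $0\le i\le\max h$. Its rank is $\lceil h\rceil$, and we may take $\psi=h+1_{\overline U}$.
\end{proof}

Let $f:X\to[-1,1]^D$ be continuous, $W\subseteq G$ finite, and $t\le|W|$. A {\it shape} is an injective map $\pi:[t]\to W\times[D]$. It determines a map $f_\pi:X\to[-1,1]^t$ whose $i$th coordinate is $f_j(wx)$, where $(w,j)=\pi(i)$. The next lemma takes the place of the towers. It attaches a test to every shape, at a total cost which does not depend on $W$.

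\begin{lemma} \label{L-source}
Let $(t,L,E,q,\zeta)$ be an $(\alpha,\varepsilon)$-test, and let $P(l)\in M_t(\Cb)$ be the orthogonal projection onto the fiber $E_l$. After rescaling $L$, there are a continuous map $\beta$ from $\Rb^t$ to the positive matrices in $M_t(\Cb)$, and a vector $c_\pi\in\Rb^t$ for each shape $\pi$, such that:
\begin{enumerate}
\item $c_\pi+L\subseteq(-1/4,1/4)^t$ for all $\pi$;
\item $\beta(l+z)=P(l)$ for all $l\in L$ and $z\in Z^t_{\alpha t}$;
\item the matrix $b_0(x)=\bigoplus_\pi\beta(f_\pi(x)-c_\pi)$ satisfies $\int\rank b_0\,d\mu\le2\varepsilon D$ for all $\mu\in M(X,G)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $\rho>0$ and numbers $c_{\pi,i}$, one for each pair $(\pi,i)$, such that the intervals $(c_{\pi,i}-\rho,c_{\pi,i}+\rho)$ are pairwise disjoint subsets of $(-1/4,1/4)$. Put $c_\pi=(c_{\pi,i})_{i\in[t]}$, and rescale $L$ into $(-\rho,\rho)^t$. This gives (1).

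By Definition~\ref{D-test}(1), addition is injective on $L\times Z^t_{\alpha t}$. So $l+z\mapsto P(l)$ is a well-defined continuous map on the compact set $L+Z^t_{\alpha t}$. It extends to a projection-valued map of the same rank on a neighborhood. Shrink the neighborhood so that each of its points has at least $t/2$ coordinates of modulus less than $\rho$. Multiplying by a cutoff function gives a map $\beta$ which satisfies (2) and vanishes off this neighborhood.

Each nonzero summand of $b_0(x)$ has rank at most $\varepsilon t$, and accounts for at least $t/2$ pairs $(\pi,i)$ with $|f_\pi(x)_i-c_{\pi,i}|<\rho$. Write $j(\pi,i)$ for the second component of $\pi(i)$. By invariance of $\mu$,
$$\int\rank b_0\,d\mu\le2\varepsilon\sum_{(\pi,i)}\mu\{x:|f_{j(\pi,i)}(x)-c_{\pi,i}|<\rho\}.$$
For each of the $D$ values of $j(\pi,i)$, the sets on the right are pairwise disjoint. This gives (3).
\end{proof}

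We can now prove the main result. The treatment of exceptional blocks in Step 3, by a cutoff and a fixed linear map, follows \cite{OAI1, EN}.

\begin{proof}[Proof of Theorem~\ref{T-main}]
If $X$ is finite then $\mdim(X)=0$. So by Lemma~\ref{L-target} it is enough to prove that $\mdim(X)\le2r'$ whenever $r$ is a comparison bound and $(r,r')$ is admissible. Fix $b_1$ and $\psi$ as in \eqref{E-admissible}, and suppose that some finite open cover $\cU$ has $m:=\mdim(\cU)>2r'$.

\smallskip
{\it Step 1: choices made before the F{\o}lner set.}
Choose $0<\alpha<1/4$ with
\begin{equation} \label{E-alpha}
(\tfrac12-2\alpha)(m-2\alpha)>r'+3\alpha.
\end{equation}
Take $f:X\to[-1,1]^D$ from Lemma~\ref{L-local} with $\eta=\alpha^2/8$. Choose $\varepsilon>0$ with $r+2\varepsilon D<\inf_\mu\int\rank b_1\,d\mu$. Take finitely many $(\alpha,\varepsilon)$-tests as in Theorem~\ref{T-tests}.

For each of these tests $(t,L,E,q,\zeta)$, choose a finite set $W\ni e_G$ with $|W|\ge2t/\alpha$, and apply Lemma~\ref{L-source} to get $\beta$, $c_\pi$ and $b_0$. Since $r$ is a comparison bound, $b_0\precsim b_1$. Hence there is a rectangular matrix $v$, whose entries have Fourier support in a finite set $K\ni e_G$, such that
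\begin{equation} \label{E-witness}
\|v^*b_1v-b_0\|<1/2.
\end{equation}

Now let $F$ be sufficiently invariant for all these data. Take $I\subseteq F\times[D]$ from Lemma~\ref{L-local}, and put $n=|I|$ and $s=\lceil\alpha^2|F|\rceil$. Lemma~\ref{L-adapted}(2) gives $n\ge\cD(\cU^F)$, so
\begin{equation} \label{E-n}
(m-\alpha)|F|\le n\le(m+\alpha^2/8)|F|.
\end{equation}
We also have $s\le2\alpha^2|F|<n$, because $m>2\alpha$. In Steps 2 and 3 we work with one test at a time.

\smallskip
{\it Step 2: a bundle over a submanifold of $\Rb^I$.}
For a shape $\pi$ and $g\in G$, call $\{(wg,j):(w,j)\in\pi([t])\}$ a {\it block}, and order it by $\pi$. Take a maximal family of disjoint blocks in $I$, given by pairs $(\pi_\nu,g_\nu)$, $1\le\nu\le J$. These pairs are distinct, and $g_\nu\in W^{-1}F$. The component of $f_I(x)$ in the $\nu$th block is $f_{\pi_\nu}(g_\nu x)$.

Let $I_0$ be the rest of $I$. By maximality it has fewer than $t$ points in each set $Wg\times[D]$. Summing over $g\in W^{-1}F$ gives $|W||I_0|\le t|W^{-1}F|\le2t|F|$. Thus $|I_0|\le\alpha|F|$, and $Jt\ge(m-2\alpha)|F|$ by \eqref{E-n}. With \eqref{E-alpha} this yields
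\begin{equation} \label{E-height}
Jq>(r'+3\alpha)|F|.
\end{equation}
Put
$$\cL=\prod_{\nu=1}^J(c_{\pi_\nu}+L)\times\{0\}^{I_0}\subseteq(-1/4,1/4)^I.$$
Its normal bundle is trivial. Let $\cE\subseteq\cL\times(\Cb^t)^J$ be the external direct sum of $J$ copies of $E$. If $\Delta$ is the degree of the test, then
\begin{equation} \label{E-degree}
\bar c_{Jq}(\cE)\cdot(\zeta\times\dots\times\zeta)=\Delta^J.
\end{equation}
Indeed, in the Whitney formula every term other than $\bar c_q(E)\times\dots\times\bar c_q(E)$ has a factor $\bar c_i(E)$ with $i>q$, and then $\bar c_i(E)\zeta=0$ for reasons of dimension.

\smallskip
{\it Step 3: an embedding of its pullback.}
For $x\in X$ let $\lambda_x$ be the orbit representation of $A$ on $\ell^2(G)$. In it $G$ acts by left translation, and $h\in C(X)$ multiplies $\delta_g$ by $h(gx)$. Put $F'=KW^{-1}F$ and $Q_1=\lfloor(r'+\alpha)|F|\rfloor$. For sufficiently invariant $F$ we have
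\begin{equation} \label{E-orbit}
\sum_{g\in F'}\rank b_1(gx)\le Q_1\qquad\text{for all }x\in X.
\end{equation}
Otherwise a weak$^*$ limit of orbit averages would be an invariant measure with $\int\psi\,d\mu\ge r'+\alpha$, by upper semicontinuity of $\psi$.

Recall that for all $N$ and $Q$ there is a linear map $\Cb^N\to\Cb^Q$ with no nonzero $Q$-sparse vector in its kernel, given by a Vandermonde matrix. Regard $\xi=(\xi_\nu)\in(\Cb^t)^J$ as a vector in $\ell^2(G)\otimes\bigoplus_\pi\Cb^t$ by putting $\xi_\nu$ at the site $g_\nu$ in the summand $\pi_\nu$. The vector $\lambda_x(b_1^{1/2}v)\xi$ is supported on $F'$. It is $Q_1$-sparse by \eqref{E-orbit}, since $b_1$ is diagonal. Composing with a fixed Vandermonde map, we obtain linear maps $T(x):(\Cb^t)^J\to\Cb^{Q_1}$ which depend continuously on $x$. By \eqref{E-witness}, $T(x)\xi\neq0$ whenever $\xi\ne0$ and
\begin{equation} \label{E-half}
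\sum_\nu\big\langle\beta(f_{\pi_\nu}(g_\nu x)-c_{\pi_\nu})\xi_\nu,\xi_\nu\big\rangle\ge\tfrac12\|\xi\|^2.
\end{equation}

By Lemma~\ref{L-source}(2) there is a continuous $\chi:[-2,2]^t\to[0,1]$, equal to $1$ on $Z^t_{\alpha t}$, such that $\|\beta(l+z)-P(l)\|<1/2$ for all $l\in L$ whenever $\chi(z)>0$. For $z\in Z^n_s$ with block components $z_\nu$, put $\chi_z\xi=(\chi(z_\nu)\xi_\nu)_\nu$. At most $s/(\alpha t)$ of the $z_\nu$ lie outside $Z^t_{\alpha t}$. Therefore $\xi-\chi_z\xi$ is $Q_2$-sparse, where $Q_2=\lfloor s/\alpha\rfloor\le2\alpha|F|$. Fix a Vandermonde map $T':(\Cb^t)^J\to\Cb^{Q_2}$.

Call a pair $(p,T)\in[-1,1]^I\times{\rm Hom}((\Cb^t)^J,\Cb^{Q_1})$ {\it good} if, for every $z\in Z^n_s$ with $p-z\in\cL$, the map
\begin{equation} \label{E-embedding}
\xi\longmapsto\big(T\chi_z\xi,\ T'(\xi-\chi_z\xi)\big)\in\Cb^{Q_1+Q_2}
\end{equation}
is injective on $\cE_{p-z}$. The good pairs form an open set, because $Z^n_s$ and the unit sphere bundle of $\cE$ are compact.

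Each pair $(f_I(x),T(x))$ is good. To see this, let $f_I(x)-z\in\cL$. Then $f_{\pi_\nu}(g_\nu x)-c_{\pi_\nu}=l_\nu+z_\nu$ with $l_\nu\in L$, and the fiber of $\cE$ is $\bigoplus_\nu E_{l_\nu}$. For $\xi$ in this fiber, $\chi_z\xi$ satisfies \eqref{E-half} by the choice of $\chi$. So if \eqref{E-embedding} sends $\xi$ to zero, then both $\chi_z\xi$ and $\xi-\chi_z\xi$ vanish.

\smallskip
{\it Step 4: compression.}
Let $\iota(x)$ consist of $f_I(x)$ and the maps $T(x)$ for all of our finitely many tests. This maps $X$ into the product of $[-1,1]^I$ with a finite-dimensional vector space. By Step 3, $\iota(X)$ lies in a compact polyhedron $Y$ whose points are good for every test. Let $\tilde f:Y\to[-1,1]^I$ be the coordinate projection, so that $f_I=\tilde f\circ\iota$.

For each test, \eqref{E-embedding} embeds the pullback of $\cE$ to
$$\{(y,z)\in Y\times Z^n_s:\tilde f(y)-z\in\cL\}$$
in a trivial bundle of rank $Q_1+Q_2\le(r'+3\alpha)|F|$. By \eqref{E-height}, \eqref{E-degree} and Lemma~\ref{L-kill}, we get $\Delta^Jo_s(\tilde f)=0$. The class $o_s(\tilde f)$ does not depend on the test, and the degrees $\Delta$ have no common prime factor. Hence $o_s(\tilde f)=0$.

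Apply Theorem~\ref{T-compression} to $\tilde f$, and compose the resulting map with $\iota^{\times M}$. Since $f_I^{\times M}$ is adapted to $(\cU^F)^{\times M}$, Lemma~\ref{L-adapted}(2) gives $\cD((\cU^F)^{\times M})\le nM-sM/4$. By \eqref{E-n},
$$\cD_\infty(\cU^F)\le n-s/4\le(m-\alpha^2/8)|F|.$$
This holds for every sufficiently invariant $F$. Lemma~\ref{L-powers} now gives $m\le m-\alpha^2/8$, a contradiction.
\end{proof}

In particular, the Phillips-Toms conjecture holds for every free minimal action of infinite mean dimension. At the other extreme we obtain the following.

\begin{corollary} \label{C-Z}
Consider a minimal topologically free action of a countably infinite amenable group $G$ on a compact metrizable space $X$. If $C(X)\rtimes G$ has strict comparison, is $\cZ$-stable, or has finite nuclear dimension, then $\mdim(X)=0$.
\end{corollary}
\begin{proof}
The crossed product is simple, separable, unital, nuclear and infinite-dimensional. For such algebras finite nuclear dimension implies $\cZ$-stability \cite{Winter}, which implies strict comparison \cite{Rordam}. Strict comparison gives $\rc(C(X)\rtimes G)=0$.
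\end{proof}

For free actions, the statement about $\cZ$-stability appears in \cite[Corollary 1.4]{EN}. The URP is not repeated in the wording of that corollary, but it is a hypothesis of the lower bound proved there.

The covers built in our proof live on models and need not come from equivariant constructions on $X$. For that reason the argument does not answer the following.

\begin{question}
If a free minimal action of a countably infinite amenable group has a $\cZ$-stable crossed product, must it have the small boundary property?
\end{question}

\begin{thebibliography}{99}

\bibitem{CF} P. E. Conner and E. E. Floyd. {\it The Relation of Cobordism to $K$-theories.} Lecture Notes in Math. 28, Springer, 1966.

\bibitem{DHS} E. S. Devinatz, M. J. Hopkins, and J. H. Smith. Nilpotence and stable homotopy theory I. {\it Ann. of Math.} {\bf 128} (1988), 207--241.

\bibitem{EN} G. A. Elliott and Z. Niu. Mean dimension and radius of comparison. arXiv:2610.11143.

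\bibitem{Gardella} E. Gardella. Classifiability of crossed products. arXiv:2610.06586.

\bibitem{GK} J. Giol and D. Kerr. Subshifts and perforation. {\it J. Reine Angew. Math.} {\bf 639} (2010), 107--119.

\bibitem{Gromov} M. Gromov. Topological invariants of dynamical systems and spaces of holomorphic maps I. {\it Math. Phys. Anal. Geom.} {\bf 2} (1999), 323--415.

\bibitem{HP} I. Hirshberg and N. C. Phillips. Radius of comparison and mean cohomological independence dimension. {\it Adv. Math.} {\bf 406} (2022), 108563.

\bibitem{HPS} M. J. Hopkins, J. H. Palmieri, and J. H. Smith. Vanishing lines in generalized Adams spectral sequences are generic. {\it Geom. Topol.} {\bf 3} (1999), 155--165.

\bibitem{Li} H. Li. Sofic mean dimension. {\it Adv. Math.} {\bf 244} (2013), 570--604.

\bibitem{LW} E. Lindenstrauss and B. Weiss. Mean topological dimension. {\it Israel J. Math.} {\bf 115} (2000), 1--24.

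\bibitem{Mathew} A. Mathew. Examples of descent up to nilpotence. In {\it Geometric and Topological Aspects of the Representation Theory of Finite Groups}, Springer Proc. Math. Stat. 242, Springer, 2018.

\bibitem{Naryshkin} P. Naryshkin. URP, comparison, mean dimension, and sharp shift embeddability. arXiv:2410.01757.

\bibitem{Niu} Z. Niu. Comparison radius and mean topological dimension: Rokhlin property, comparison of open sets, and subhomogeneous $C^*$-algebras. {\it J. Anal. Math.} {\bf 146} (2022), 595--672.

\bibitem{OAI1} OpenAI. Radius of comparison equals half the mean dimension. Preprint, September 2026, github.com/openai/math.

\bibitem{OAI2} OpenAI. Filtered products and boundary-preserving compression in complex cobordism. Preprint, September 2026, github.com/openai/math.

\bibitem{OW} D. S. Ornstein and B. Weiss. Entropy and isomorphism theorems for actions of amenable groups. {\it J. Anal. Math.} {\bf 48} (1987), 1--141.

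\bibitem{Ravenel} D. C. Ravenel. {\it Complex Cobordism and Stable Homotopy Groups of Spheres.} Second edition, AMS Chelsea, 2004.

\bibitem{Rordam} M. R{\o}rdam. The stable and the real rank of $\cZ$-absorbing $C^*$-algebras. {\it Internat. J. Math.} {\bf 15} (2004), 1065--1084.

\bibitem{Toms} A. S. Toms. Flat dimension growth for $C^*$-algebras. {\it J. Funct. Anal.} {\bf 238} (2006), 678--708.

\bibitem{Villadsen} J. Villadsen. Simple $C^*$-algebras with perforation. {\it J. Funct. Anal.} {\bf 154} (1998), 110--116.

\bibitem{Winter} W. Winter. Nuclear dimension and $\cZ$-stability of pure $C^*$-algebras. {\it Invent. Math.} {\bf 187} (2012), 259--342.

\end{thebibliography}

\end{document}
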